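\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{op}{Open Problem}[section]

\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Two-sided bounds on spectral gaps with convex potentials]{Dimension-free two-sided bounds on spectral gaps of Schr\"odinger operators with convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the fundamental gap of a Dirichlet Schr\"odinger operator with a convex potential on a convex domain in $\R^n$ up to a factor of $5/2$, for every $n$. The gap lies between $2/(5\sigma^2)$ and $1/\sigma^2$, where $\sigma^2$ is the largest directional variance of the ground state. Thus ground states satisfy the Kannan--Lov\'asz--Simonovits inequality, with a better constant than is possible for general log-concave measures. The method also bounds higher gaps from below, giving for example $\lambda_{n+2} - \lambda_2 \geq (\lambda_2 - \lambda_1)/4$. As an application we reverse the Payne--P\'olya--Weinberger inequality: every convex domain has a linear image on which $\lambda_2/\lambda_1 \geq 1 + c/n$, with $c > 0$ universal.
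\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $\Omega \subset \R^n$ be a bounded convex domain, $n \geq 1$, and let $V : \Omega \to \R$ be bounded and convex. These hypotheses apply to all the results of this section. The eigenvalues of
\begin{equation}
\label{eq:Prob}
\begin{cases}
-\Delta u + Vu = \lambda u & \text{in } \Omega,\\
u = 0 & \text{on } \partial\Omega,
\end{cases}
\end{equation}
repeated according to multiplicity, form a sequence
\[\lambda_1 < \lambda_2 \leq \lambda_3 \leq \dots \to \infty,\]
and the fundamental gap is
\[\Lambda = \Lambda(\Omega,V) = \lambda_2 - \lambda_1.\]
If $D$ is the diameter of $\Omega$ then $\Lambda \geq 3\pi^2/D^2$. This is due to Lavine \cite{Lav} for $n = 1$ and to Andrews and Clutterbuck \cite{AC} in general. The inequality identifies the worst case, but for a given domain and potential it may be far from the truth. On the unit cube with $V = 0$, for instance, the bound is $3\pi^2/n$ while the gap is $3\pi^2$. Our aim is to find the size of the gap for \emph{each} pair $(\Omega,V)$, with constants that do not depend on the dimension. The answer is given by the spread of the ground state.

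\begin{defi}
Let $u_1 > 0$ be the $L^2$-normalized ground state of (\ref{eq:Prob}). The \emph{ground state measure} is $d\mu = u_1^2\,dx$, and $\Cov = \Cov(\Omega,V)$ is its covariance matrix. The \emph{ground state variance} $\sigma^2$ is the largest eigenvalue of $\Cov$, that is,
\[\sigma^2 = \max_{|\theta| = 1} \bigg\{ \int (x \cdot \theta)^2 \, d\mu - \Big( \int x \cdot \theta \, d\mu \Big)^2 \bigg\}.\]
We call the ground state \emph{isotropic} if $\Cov = \sigma^2 I$.
\end{defi}

\begin{theorem}
\label{thm:Main}
In every dimension,
\[\frac{2}{5\sigma^2} \leq \Lambda(\Omega,V) \leq \frac{1}{\sigma^2}.\]
\end{theorem}

\noindent The upper bound is the classical one obtained from the trial functions $(x \cdot \theta - c)u_1$, and it is attained in the limit of a harmonic oscillator. The content of the theorem is the lower bound. For the unit cube it gives $\Lambda \geq 12.2$ for all $n$. Whenever the ground state is isotropic it gives $\Lambda \geq 4n/(5D^2)$, because $\tr\Cov \leq D^2/2$.

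The gap is the reciprocal of the Poincar\'e constant of $\mu$, and $\mu$ is log-concave by a theorem of Brascamp and Lieb \cite{BL}. Theorem \ref{thm:Main} therefore says that ground state measures satisfy the inequality conjectured by Kannan, Lov\'asz, and Simonovits \cite{KLS} for all log-concave measures. It says more than any such general inequality can. For the measure $e^{-x}\,dx$ on a long interval the product of the spectral gap and the variance is close to $1/4$, which is less than $2/5$.

The theorem has a formulation that involves only first eigenvalues. Recall that $\lambda_2$ is the least value of $\max_\pm \lambda_1(\Omega_\pm,V)$ over pairs of disjoint subdomains $\Omega_\pm$. Up to a universal factor in the gap, one flat cut does as well as the nodal partition.

\begin{cor}
\label{cor:Cut}
There is a hyperplane that divides $\Omega$ into two pieces $\Omega_\pm$ with
\[\Lambda(\Omega,V) \leq \max_\pm \lambda_1(\Omega_\pm,V) - \lambda_1(\Omega,V) \leq 30\,\Lambda(\Omega,V).\]
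\end{cor}

Our second theorem concerns higher gaps. On a ball with $V = 0$ one has $\lambda_2 = \dots = \lambda_{n+1}$, so $\lambda_{n+2}$ is the first eigenvalue that could be separated from $\lambda_2$ in general. It always is, by a fixed fraction of the fundamental gap.

\begin{theorem}
\label{thm:Higher}
In every dimension,
\[\lambda_{n+2} - \lambda_2 \geq \frac{1}{4}(\lambda_2 - \lambda_1).\]
Moreover, if $k \geq 0$ and $j > 1 + n + \dots + n^k$ then
\[\lambda_j - \lambda_1 \geq (1 + k/3)^{2/3}\,(\lambda_2 - \lambda_1).\]
\end{theorem}

\noindent The exponent $2/3$ cannot be increased, as steep linear potentials on an interval show. This theorem has no counterpart for general log-concave measures. For $e^{-x}\,dx$ on $(0,\ell)$ the nonzero eigenvalues are $1/4 + k^2\pi^2/\ell^2$, and they merge as $\ell \to \infty$. Combining Theorem \ref{thm:Higher} with \cite{AC} gives a diameter bound.

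\begin{cor}
\label{cor:Diam}
If $\Omega$ has diameter $D$ then $\lambda_{n+2} - \lambda_2 \geq 3\pi^2/(4D^2)$.
\end{cor}

Finally take $V = 0$. The Payne--P\'olya--Weinberger inequality \cite{PPW,Th} states that $\lambda_2/\lambda_1 \leq 1 + 4/n$. Long thin domains have a ratio close to $1$, so a reverse inequality can only hold after the domain is put in a suitable linear position. We show that it then holds with the same dependence on $n$.

\begin{theorem}
\label{thm:PPW}
Let $V = 0$ and $c = 1/26000$. If the ground state of $\Omega$ is isotropic then
\[1 + \frac{c}{n} \leq \frac{\lambda_2}{\lambda_1} \leq 1 + \frac{4}{n}.\]
Every bounded convex domain has an invertible linear image whose ground state is isotropic.
\end{theorem}

\noindent No change of position is needed when the symmetry group of $\Omega$ acts irreducibly on $\R^n$. This covers the regular polytopes and the unit balls of all norms that are invariant under permutations and sign changes of the coordinates. We have not tried to optimize $c$.

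The proofs use the convexity of $V$ twice. The Hessian $H$ of $-\log u_1$ is nonnegative, and it also satisfies the differential inequality $LH \leq 2H^2$, where $L$ is the ground state diffusion operator. We study the lowest eigenvalue $E(s)$ of $-L + sH$ acting on vector fields. It turns out that $E(2) = \Lambda$. The differential inequality yields a relation between $E(s)$, its slope, and its value at a larger argument, and this relation forces $E$ to grow at least like $s^{2/3}$. Theorem \ref{thm:Main} comes from the slope of $E$ at $s = 2$, and Theorem \ref{thm:Higher} from its growth.

\section{\textbf{Literature}}

Most work on the gap has sought the best bound in terms of the diameter. For the Neumann Laplacian this is the theorem of Payne and Weinberger \cite{PW}. In the Dirichlet case the first bound was found by Singer, Wong, Yau, and Yau \cite{SWYY}, and the sharp bounds are in \cite{AB89,Lav,AC}. Amato, Bucur, and Fragal\`a \cite{ABF} added a remainder term involving the width. On an interval, Andrews, Clutterbuck, and Hauer \cite{ACH2} and Ashbaugh and Kielty \cite{AK} obtained sharp bounds for Robin conditions, which join the Neumann and Dirichlet cases. The paper \cite{AK} was the starting point for this one. For an individual convex planar domain, the length scale governing the first two eigenfunctions was identified by Jerison \cite{J} and Grieser and Jerison \cite{GJ}.

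With Neumann conditions and $V = 0$ the ground state is constant, and a dimension-free lower bound $\Lambda \geq c/\sigma^2$ is exactly the Kannan--Lov\'asz--Simonovits conjecture for convex bodies. The best estimate for log-concave measures that we know in the refereed literature is Klartag's bound \cite{K23}, which gives $\Lambda \geq c/(\sigma^2 \log n)$ in our setting for $n \geq 2$. That subject is moving quickly, and stronger general bounds may be available. We use none of them. By the examples in the introduction, no result valid for all log-concave measures can give the constant in Theorem \ref{thm:Main} or the conclusion of Theorem \ref{thm:Higher}.

Several ingredients of our argument are known. The operator $-L + 2H$ on vector fields is the one used by Helffer and Sj\"ostrand \cite{HS}. Klartag \cite{K09,K23} combined Bochner's formula with the Poincar\'e inequality for the derivatives of an eigenfunction, to show that its gradient has nonzero mean. The last step in our proof of Theorem \ref{thm:Main} is his argument. Barthe and Klartag \cite{BK} showed in the same way that the multiplicity of the first nonzero eigenvalue is at most $n$, and Theorem \ref{thm:Higher} is a quantitative form of this for ground states. The eigenvalue count in Section \ref{sec:Higher} is of the kind used by Bonnefont and Joulin \cite{BJ} under pointwise Hessian bounds. Differential inequalities for $H$ appear in the maximum principle proof of log-concavity in \cite{SWYY}. To our knowledge the use of the family $-L + sH$, and Lemmas \ref{lem:Step} and \ref{lem:Growth}, are new.

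The sharp upper bound on $\lambda_2/\lambda_1$ is attained by the ball, as Ashbaugh and Benguria proved \cite{AB92}. Reversing an isoperimetric inequality by a choice of linear position goes back to Ball \cite{Ball}, and Bucur and Fragal\`a \cite{BF} studied such questions for $\lambda_1$. Our proof of Theorem \ref{thm:PPW} estimates the Fisher information of a sum of independent random vectors by means of a Poincar\'e inequality. This idea is due to Johnson and Barron \cite{JB} and to Artstein, Ball, Barthe, and Naor \cite{ABBN}. We implement it with a variant of the Stein kernel of Courtade, Fathi, and Pananjady \cite{CFP}, expanded to third order.

\section{\textbf{Open problems and questions}}

\subsection*{Optimal constants:} Let $-a_1 > -a_2 > \dots$ be the zeros of the Airy function. For $V(x) = Kx$ on $(0,1)$, letting $K \to \infty$ gives
\[\Lambda\sigma^2 \to \frac{4}{45}a_1^2(a_2 - a_1) \approx 0.850 \qquad \text{and} \qquad \frac{\lambda_3 - \lambda_2}{\lambda_2 - \lambda_1} \to \frac{a_3 - a_2}{a_2 - a_1} \approx 0.819.\]
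So the constants $2/5$ and $1/4$ in Theorems \ref{thm:Main} and \ref{thm:Higher} cannot be raised beyond these values.
\begin{op}
Find the best dimension-free constants in Theorems \ref{thm:Main} and \ref{thm:Higher}. Are they given by the Airy operator?
\end{op}

\subsection*{Robin conditions:} Theorem \ref{thm:Main} treats the Dirichlet end of the Robin family. Our method does not reach finite Robin parameters, since the ground state then need not be log-concave \cite{ACH1}. For negative parameters the gap can even be arbitrarily small at fixed diameter \cite{Kielty}.
\begin{op}
For which convex domains, convex potentials, and Robin parameters is $\Lambda\sigma^2$ bounded below by a universal constant?
\end{op}

\subsection*{The smallest ratio:} The cube has $\lambda_2/\lambda_1 = 1 + 3/n$ and the equilateral triangle has $\lambda_2/\lambda_1 = 7/3$.
\begin{op}
Determine the least value of $\lambda_2/\lambda_1$ among convex domains in $\R^n$ with isotropic ground state. Is it attained by the regular simplex?
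\end{op}

\section{\textbf{Preliminary lemmas}}

It is convenient to remove the boundary. Call a potential \emph{regular} if $V \in C^\infty(\R^n)$ and
\[2\omega_-^2 I \leq \nabla^2 V \leq 2\omega_+^2 I \quad \text{on } \R^n\]
for some constants $0 < \omega_- \leq \omega_+$. Then $-\Delta + V$ has discrete spectrum in $L^2(\R^n)$, and we define $\lambda_j$, $u_1$, $\mu$, $\Lambda$, $\Cov$, and $\sigma$ as before. None of our estimates will depend on $\omega_\pm$.

\begin{lemma}
\label{lem:Approx}
Given $(\Omega,V)$ as in the introduction, there are regular potentials $V_k$ whose eigenvalues and ground state covariance matrices converge to those of $(\Omega,V)$, and whose ground states converge to $u_1$ weakly in $H^1(\R^n)$.
\end{lemma}

\begin{proof}
We may assume $V \geq 0$. The function
\[U_k(x) = \inf_{y \in \Omega} \big\{ V(y) + k|x - y|^2 \big\}\]
is convex on $\R^n$, and $U_k - k|x|^2$ is concave. Also $U_k \geq k \dist(\cdot,\Omega)^2$, and $U_k$ increases pointwise to $V$ on $\Omega$. Let $\varphi_k$ be a smooth even probability density supported in the ball of radius $1/k$. Then $U_k \leq U_k * \varphi_k \leq U_k + 1/k$, and $V_k = U_k * \varphi_k + |x|^2/k$ is regular.

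Since $V_k \leq V + O(1/k)$ on $\Omega$, the min--max principle gives $\limsup_k \lambda_j(V_k) \leq \lambda_j(\Omega,V)$. Hence for each $j$ the orthonormal eigenfunctions $u_{j,k}$ of $-\Delta + V_k$ are bounded in $H^1(\R^n)$ and satisfy $\int \dist(x,\Omega)^2 u_{j,k}^2 \, dx = O(1/k)$. By Rellich's theorem every subsequence has a further subsequence along which they converge, weakly in $H^1(\R^n)$ and strongly in $L^2((1 + |x|^2)\,dx)$. The limits are orthonormal and vanish outside $\overline\Omega$, so they belong to $H_0^1(\Omega)$. By weak lower semicontinuity and Fatou's lemma, the Rayleigh quotient of $(\Omega,V)$ on the span of the first $j$ limits is at most the lower limit of $\lambda_j(V_k)$ along the subsequence. Thus $\lambda_j(V_k) \to \lambda_j(\Omega,V)$, and the limit of the positive functions $u_{1,k}$ is $u_1$. The convergence in $L^2((1 + |x|^2)\,dx)$ gives convergence of the covariance matrices.
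\end{proof}

For the rest of this section and in the next, $V$ is regular unless we say otherwise. Put
\[\psi = -\log u_1, \qquad H = \nabla^2\psi, \qquad L = \Delta - 2\nabla\psi \cdot \nabla.\]
The operator $L$ acts on vectors and matrices entry by entry, and $\|\cdot\|$ is the norm of $L^2(\mu)$. Multiplication by $u_1$ is a unitary map from $L^2(\mu)$ to $L^2(\R^n)$ which carries $-L$ to $-\Delta + V - \lambda_1$. So $-L$ is essentially self-adjoint on $C_c^\infty(\R^n)$, its quadratic form is $\|\nabla g\|^2$ on $H^1(\mu)$, and its eigenvalues are
\[\nu_j = \lambda_{j+1} - \lambda_1, \qquad j = 0,1,2,\dots.\]
We write $\mathcal{D}$ for the domain of $L$ and $f_0 = 1, f_1, f_2, \dots$ for orthonormal eigenfunctions. Since $\nu_1 = \Lambda$, we have the Poincar\'e inequality
\begin{equation}
\label{eq:Poincare}
\Lambda \Big( \|g\|^2 - \Big( \int g \, d\mu \Big)^2 \Big) \leq \|\nabla g\|^2, \qquad g \in H^1(\mu).
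\end{equation}

The lower bound on $H$ in the next lemma is due to Brascamp and Lieb \cite[Theorem 6.1]{BL}, and the upper bound follows from the same argument.

\begin{lemma}
\label{lem:Hess}
We have $\omega_- I \leq H \leq \omega_+ I$ and
\begin{equation}
\label{eq:LH}
LH = 2H^2 - \nabla^2 V \leq 2H^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega > 0$, $U = V - \omega^2|x|^2$, and $v = e^{-\omega|x|^2/2}$. The Feynman--Kac and Girsanov formulas give
\[\big(e^{-t(-\Delta + V)}v\big)(x) = e^{-n\omega t}\, v(x)\, \EE \exp\Big( -\int_0^t U(e^{-2\omega r}x + Z_r) \, dr \Big),\]
where $Z$ is an Ornstein--Uhlenbeck process starting at the origin. If $\omega = \omega_-$ then $U$ is convex, and the expectation is log-concave in $x$ by Pr\'ekopa's theorem. If $\omega = \omega_+$ then $U$ is concave, and the expectation is log-convex in $x$ by H\"older's inequality. Multiplying by $e^{\lambda_1 t}$ and letting $t \to \infty$, we see that $u_1/v$ is log-concave in the first case and log-convex in the second. This proves the bounds on $H$.

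The eigenvalue equation reads $\Delta\psi - |\nabla\psi|^2 = \lambda_1 - V$. One differentiation gives $L\partial_i\psi = -\partial_i V$. A second gives (\ref{eq:LH}), because
\begin{equation}
\label{eq:Comm}
\nabla Lg = L\nabla g - 2H\nabla g
\end{equation}
for every smooth function $g$.
\end{proof}

\begin{lemma}
\label{lem:Ident}
\hspace{0mm}\\
(i) If $g \in \mathcal{D}$ then $\nabla g \in H^1(\mu)^n$ and
\[\|Lg\|^2 = \|\nabla^2 g\|^2 + 2\int \nabla g \cdot H\nabla g \, d\mu.\]
(ii) The vector fields $\nabla f_j$, $j \geq 1$, are mutually orthogonal elements of $\mathcal{D}^n$, with $\|\nabla f_j\|^2 = \nu_j$ and $(-L + 2H)\nabla f_j = \nu_j \nabla f_j$.\\
(iii) If $\eta \in \mathcal{D}^n$ is a smooth vector field then
\[\int H\eta \cdot L\eta \, d\mu + \sum_k \int \partial_k\eta \cdot H\partial_k\eta \, d\mu \leq \|H\eta\|^2.\]
\end{lemma}

\begin{proof}
Part (i) is Bochner's formula. For $g \in C_c^\infty$ it follows by pairing (\ref{eq:Comm}) with $\nabla g$, and it extends to $\mathcal{D}$ because $C_c^\infty$ is a core and $H$ is nonnegative and bounded.

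The equation in (ii) holds pointwise by (\ref{eq:Comm}). Thus both $\nabla f_j$ and $L\nabla f_j$ are in $L^2(\mu)^n$, so $\nabla f_j \in \mathcal{D}^n$ by essential self-adjointness. Also $\int \nabla f_i \cdot \nabla f_j \, d\mu = \nu_j\delta_{ij}$.

For (iii), let $A = \eta\eta^T$, and note that $A$, $\nabla A$, and $LA$ are $\mu$-integrable. Take a smooth function $0 \leq \chi \leq 1$ of compact support that equals $1$ on the unit ball, and let $\chi_R(x) = \chi(x/R)$. By (\ref{eq:LH}),
\[\int \tr\big(H\,L(\chi_R A)\big) \, d\mu = \int \chi_R\, \eta \cdot (LH)\eta \, d\mu \leq 2\|H\eta\|^2.\]
Since $\nabla\psi$ grows at most linearly, $\nabla\chi_R$ and $L\chi_R$ are bounded uniformly for $R \geq 1$. They vanish for $|x| < R$, and $H$ is bounded, so the left side tends to $\int \tr(H\,LA)\,d\mu$ as $R \to \infty$. Finally
\[\tr(H\,LA) = 2H\eta \cdot L\eta + 2\sum_k \partial_k\eta \cdot H\partial_k\eta. \qedhere\]
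\end{proof}

\section{\textbf{The gap and the ground state variance}}

For $s \geq 2$ the operator $-L + sH$ on $L^2(\mu)^n$ is a bounded symmetric perturbation of $-L$. It is therefore self-adjoint on $\mathcal{D}^n$ with discrete spectrum, and its lowest eigenvalue is
\begin{equation}
\label{eq:E}
E(s) = \min \bigg\{ \|\nabla\zeta\|^2 + s\int \zeta \cdot H\zeta \, d\mu ~:~ \zeta \in H^1(\mu)^n, ~ \|\zeta\| = 1 \bigg\}.
\end{equation}
Here $\|\nabla\zeta\|^2 = \sum_{j,k}\|\partial_k\zeta_j\|^2$. By Lemma \ref{lem:Hess} the function $E$ is continuous and $E(s) \geq \omega_- s$. By Lemma \ref{lem:Ident}(ii) we have $E(2) \leq \Lambda$.

A minimizer $\eta$ in (\ref{eq:E}) lies in $\mathcal{D}^n$, is smooth, and solves $L\eta = sH\eta - E(s)\eta$. Let
\[\phi = \frac{s}{E(s)} \int \eta \cdot H\eta \, d\mu\]
be the share of its energy that is carried by $H$, so that
\begin{equation}
\label{eq:Share}
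\|\nabla\eta\|^2 = (1 - \phi)E(s).
\end{equation}
The following lemma is the main step. It says that $\phi$ can be small only if $E$ hardly grows beyond $s$.

\begin{lemma}
\label{lem:Step}
Let $s \geq 2$ and $s^* = 2 + s^2/(s - 1)$. For every minimizer $\eta$ at $s$,
\[(1 - \phi)\,\frac{E(s^*)}{E(s)} \leq 1 - \phi + \frac{\phi}{s - 1}.\]
\end{lemma}

\begin{proof}
Write $E = E(s)$, and set
\[q = \|H\eta\|^2, \qquad K = \sum_j \|\nabla^2\eta_j\|^2.\]
The matrix $H$ can act on either index of $\partial_k\eta_j$, which gives the two quantities
\[\gamma_1 = \sum_k \int \partial_k\eta \cdot H\partial_k\eta \, d\mu, \qquad \gamma_2 = \sum_j \int \nabla\eta_j \cdot H\nabla\eta_j \, d\mu.\]
Recall that $\int \eta \cdot H\eta \, d\mu = \phi E/s$. Substituting $L\eta = sH\eta - E\eta$ into Lemma \ref{lem:Ident}(iii) yields
\begin{equation}
\label{eq:One}
(s - 1)q + \gamma_1 \leq \frac{\phi E^2}{s}.
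\end{equation}
Applying Lemma \ref{lem:Ident}(i) to each component of $\eta$ yields
\begin{equation}
\label{eq:Two}
K + 2\gamma_2 = \|sH\eta - E\eta\|^2 = s^2 q + (1 - 2\phi)E^2.
\end{equation}
Multiply (\ref{eq:One}) by $s^2/(s - 1)$ and add (\ref{eq:Two}). The terms with $q$ cancel, and we obtain
\begin{equation}
\label{eq:Three}
K + \frac{s^2}{s - 1}\gamma_1 + 2\gamma_2 \leq \Big( 1 - \phi + \frac{\phi}{s - 1} \Big)E^2.
\end{equation}

Now use the derivatives of $\eta$ as trial fields for $E(s^*)$. Summing over the $n$ fields $\partial_k\eta$, and separately over the $n$ fields $\nabla\eta_j$, gives
\[K + s^*\gamma_1 \geq E(s^*)\|\nabla\eta\|^2 \qquad \text{and} \qquad K + s^*\gamma_2 \geq E(s^*)\|\nabla\eta\|^2.\]
By the choice of $s^*$, the left side of (\ref{eq:Three}) is a convex combination of $K + s^*\gamma_1$ and $K + s^*\gamma_2$. It is therefore at least $(1 - \phi)E(s^*)E$, by (\ref{eq:Share}). Dividing by $E^2$ proves the lemma.
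\end{proof}

We compare $E$ with the function
\[b(s) = \Big( \frac{3s + 4}{10} \Big)^{2/3},\]
which satisfies $b(2) = 1$ and $b'(s)/b(s) = 2/(3s + 4)$.

\begin{lemma}
\label{lem:Growth}
We have $E(s) \geq b(s)E(2)$ for all $s \geq 2$, and every minimizer at $s = 2$ has $\phi \geq 2/5$.
\end{lemma}

\begin{proof}
The ratio $E/b$ is continuous on $[2,\infty)$ and tends to infinity, since $E(s) \geq \omega_- s$. Let $s$ be a point where it attains its minimum, and let $\eta$ be any minimizer in (\ref{eq:E}) at $s$. For $t \geq 2$,
\begin{equation}
\label{eq:Touch}
\frac{b(t)}{b(s)} \leq \frac{E(t)}{E(s)} \leq 1 + \frac{t - s}{s}\,\phi.
\end{equation}
The first inequality is the choice of $s$, and the second follows by using $\eta$ as a trial field for $E(t)$. Both are equalities at $t = s$.

\bigskip

\noindent \textbf{Case 1: ($s > 2$):} We derive a contradiction. Differentiating the outer terms of (\ref{eq:Touch}) at $t = s$ gives $\phi = 2s/(3s + 4)$, so that $\phi/(1 - \phi) = 2s/(s + 4)$. By (\ref{eq:Touch}) and Lemma \ref{lem:Step},
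\[\frac{b(s^*)}{b(s)} \leq 1 + y, \qquad \text{where } y = \frac{2s}{(s - 1)(s + 4)}.\]
Raise this to the power $3/2$, and use $s^* - s = (3s - 2)/(s - 1)$ and $(1 + y)^{3/2} \leq 1 + \frac{3}{2}y + \frac{3}{8}y^2$. The result is
\[\frac{3(3s - 2)}{(s - 1)(3s + 4)} \leq \frac{3s}{(s - 1)(s + 4)} + \frac{3s^2}{2(s - 1)^2(s + 4)^2}.\]
Clearing denominators gives $2(6s - 8)(s - 1)(s + 4) \leq s^2(3s + 4)$, that is,
\[9s^3 + 16s^2 - 96s + 64 \leq 0.\]
But at $s = 2 + r$ this polynomial equals $8 + 76r + 70r^2 + 9r^3$, which is positive for $r \geq 0$.

\bigskip

\noindent \textbf{Case 2: ($s = 2$):} This is the only remaining possibility. The first inequality in (\ref{eq:Touch}) is then the first claim of the lemma. Taking the right derivative of the outer terms at $t = 2$ gives $\phi/2 \geq b'(2) = 1/5$, which is the second.
\end{proof}

\begin{lemma}
\label{lem:Main}
We have $E(2) = \Lambda$ and $\Lambda\sigma^2 \geq 2/5$.
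\end{lemma}

\begin{proof}
Let $\eta$ be a minimizer at $s = 2$, and let $\bar\eta = \int \eta \, d\mu$. Apply (\ref{eq:Poincare}) to the components of $\eta$. With (\ref{eq:Share}) and Lemma \ref{lem:Growth} this gives
\[\Lambda(1 - |\bar\eta|^2) \leq \|\nabla\eta\|^2 \leq \frac{3}{5}E(2) \leq \frac{3}{5}\Lambda.\]
Hence $|\bar\eta|^2 \geq 2/5$.

Put $\theta = \bar\eta/|\bar\eta|$ and expand $x \cdot \theta = \sum_{j \geq 0} c_j f_j$. The series converges in $H^1(\mu)$, so
\[\theta = \sum_{j \geq 1} c_j \nabla f_j \quad \text{in } L^2(\mu)^n, \qquad \text{and} \qquad \sum_{j \geq 1} c_j^2 = \theta \cdot \Cov\theta \leq \sigma^2.\]
Both $\eta$ and $\nabla f_j$ are eigenfields of $-L + 2H$, so they are orthogonal unless $\nu_j = E(2)$. Since $\int \theta \cdot \eta \, d\mu = |\bar\eta| \neq 0$, the equality $\nu_j = E(2)$ holds for some $j \geq 1$. Thus $E(2) \geq \Lambda$, and so $E(2) = \Lambda$. Now
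\[|\bar\eta| = \int \eta \cdot \sum_{\nu_j = \Lambda} c_j \nabla f_j \, d\mu \leq \Big( \Lambda \sum_{\nu_j = \Lambda} c_j^2 \Big)^{1/2} \leq \sqrt{\Lambda}\,\sigma,\]
and squaring completes the proof.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:Main}}
For a regular potential the lower bound is Lemma \ref{lem:Main}, and the upper bound is (\ref{eq:Poincare}) with $g = x \cdot \theta$. Both pass to a general pair $(\Omega,V)$ by Lemma \ref{lem:Approx}. \qed

\subsection*{Proof of Corollary \ref{cor:Cut}}
Here $(\Omega,V)$ is as in the introduction. The left inequality holds for every cut, by the min--max principle. For the right one, choose a unit vector $\theta$ such that $x \cdot \theta$ has variance $\sigma^2$ under $\mu$. Let $m$ be its median and $\Omega_\pm = \{x \in \Omega : \pm(x \cdot \theta - m) > 0\}$. Since $\mu$ is log-concave, so is the density of $x \cdot \theta$, and a log-concave probability density on the line with variance $\sigma^2$ is bounded by $1/\sigma$ \cite[Lemma 5.5]{LV}. Each piece has measure $1/2$, and hence
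\[\int_{\Omega_\pm} (x \cdot \theta - m)^2 \, d\mu \geq \frac{1}{\sigma}\int_0^{\sigma/2} t^2 \, dt = \frac{\sigma^2}{24}.\]
The trial function $(x \cdot \theta - m)u_1$ on $\Omega_\pm$ now gives
\[\lambda_1(\Omega_\pm,V) - \lambda_1(\Omega,V) \leq \frac{\mu(\Omega_\pm)}{\int_{\Omega_\pm}(x \cdot \theta - m)^2 \, d\mu} \leq \frac{12}{\sigma^2} \leq 30\Lambda. \qed\]

\section{\textbf{Higher gaps --- proof of Theorem \ref{thm:Higher}}}
\label{sec:Higher}

By Lemma \ref{lem:Approx} we may assume that $V$ is regular. Let $s \geq 2$. Lemmas \ref{lem:Growth} and \ref{lem:Main} give the operator inequality
\[-L + 2H = \Big(1 - \frac{2}{s}\Big)(-L) + \frac{2}{s}(-L + sH) \geq \Big(1 - \frac{2}{s}\Big)(-L) + \frac{2}{s}\,b(s)\Lambda\]
on vector fields. We compare the eigenvalues of the two sides, counted from the bottom starting with index $1$. By Lemma \ref{lem:Ident}(ii), the $j$th eigenvalue of $-L + 2H$ is at most $\nu_j$. The spectrum of $-L$ on vector fields consists of $n$ copies of $\nu_0,\nu_1,\dots$, so its eigenvalue of index $nl + 1$ is $\nu_l$. The min--max principle therefore gives
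\begin{equation}
\label{eq:Rec}
\nu_{nl+1} \geq \Big(1 - \frac{2}{s}\Big)\nu_l + \frac{2}{s}\,b(s)\Lambda, \qquad \text{for } l \geq 0 \text{ and } s \geq 2.
\end{equation}

Take $l = 1$ and $s = 12$. Since $b(12) = 4^{2/3} > 5/2$, we find
\[\lambda_{n+2} - \lambda_1 = \nu_{n+1} \geq \Big( \frac{5}{6} + \frac{1}{6} \cdot \frac{5}{2} \Big)\Lambda = \frac{5}{4}\Lambda.\]
This is the first assertion of the theorem.

For the second, let $d_k = 1 + n + \dots + n^k$ and $y_k = (1 + k/3)^{2/3}$. We prove by induction that $\nu_{d_k} \geq y_k\Lambda$. The case $k = 0$ is an equality. Assume the bound for some $k$, write $y = y_k$, and choose $s$ with $b(s) = 3y$. Then $2 \leq s \leq 10\sqrt{3}\,y^{3/2}$. Since $d_{k+1} = nd_k + 1$, inequality (\ref{eq:Rec}) gives
\[\frac{\nu_{d_{k+1}}}{\Lambda} \geq y + \frac{4y}{s} \geq y + \frac{2}{5\sqrt{3}}\,y^{-1/2}.\]
By convexity of $t \mapsto t^{3/2}$, the right side raised to the power $3/2$ is at least $y^{3/2} + \sqrt{3}/5$. This exceeds $y^{3/2} + 1/3 = y_{k+1}^{3/2}$, which completes the induction. If $j > d_k$ then $\lambda_j - \lambda_1 \geq \nu_{d_k}$, and the theorem follows. \qed

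\begin{remark}
When $n = 1$ the second assertion reads $\lambda_{k+2} - \lambda_1 \geq (1 + k/3)^{2/3}\Lambda$. For $V(x) = Kx$ on $(0,1)$ the ratio $(\lambda_{k+2} - \lambda_1)/\Lambda$ tends to $(a_{k+2} - a_1)/(a_2 - a_1)$ as $K \to \infty$, and $a_k \sim (3\pi k/2)^{2/3}$. This is why the exponent is optimal.
\end{remark}

\section{\textbf{The reverse Payne--P\'olya--Weinberger inequality}}

Theorem \ref{thm:Main} bounds $\Lambda$ from below, so it remains to bound $\lambda_1$ from above and to construct the position. For the first task, observe that averaging independent samples from $\mu$ does not increase the potential energy, by convexity. Since the ground state minimizes the total energy, averaging cannot decrease the kinetic energy. We show that it would do so if the kinetic energy were much larger than $n\Lambda$.

\begin{lemma}
\label{lem:Kinetic}
Let $(\Omega,V)$ be as in the introduction, and let $\beta \in (0,1]$ be the smallest eigenvalue of $\Lambda\Cov$. Then
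\[\int |\nabla u_1|^2 \, dx \leq 104\,\beta^{-6}\, n\Lambda.\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Approx} and weak lower semicontinuity we may assume that $V$ is regular. Write $T = \int |\nabla u_1|^2 \, dx$.

\bigskip

\noindent \underline{Two integration by parts formulas}: Define $g = (g_1,\dots,g_n)$ by $g_j = \Lambda(\Lambda - L)^{-1}x_j$, and let $W$ be the matrix with entries $W_{jk} = \partial_k g_j$. For a unit vector $v$,
\[v \cdot g = \Lambda\int_0^\infty e^{-\Lambda t}\, e^{tL}(v \cdot x) \, dt.\]
Because $H \geq 0$, the semigroup $e^{tL}$ does not increase Lipschitz constants (see \cite[\S 3.2]{BGL}). So $v \cdot g$ is $1$-Lipschitz, and the operator norm of $W$ is at most $1$ at every point.

Let $\overline W = \int W \, d\mu$. Its entries are $\int \nabla g_j \cdot \nabla x_k \, d\mu$, so it is symmetric by the spectral theorem. If $v \cdot x = \sum_j c_j f_j$ then $\sum_j \nu_j c_j^2 = 1$, and
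\[v \cdot \overline W v = \sum_{j \geq 1} \frac{\Lambda\nu_j}{\Lambda + \nu_j}\,c_j^2 \geq \frac{\Lambda}{2}\, v \cdot \Cov v \geq \frac{\beta}{2}, \qquad \|v \cdot Lg\|^2 = \sum_{j \geq 1} \frac{\Lambda^2\nu_j^2}{(\Lambda + \nu_j)^2}\,c_j^2 \leq \frac{\Lambda}{4}.\]
Now set
\[Y = I - \overline W^{-1}W, \qquad \rho = -\overline W^{-1}Lg, \qquad \xi = 2\nabla\psi, \qquad \kappa = 4/\beta^2.\]
The matrix field $Y$ and the vector fields $\rho$ and $\xi$ all have mean zero under $\mu$. The estimates above give, for every $v \in \R^n$,
\begin{equation}
\label{eq:Norms}
\|Yv\|^2 \leq \kappa|v|^2, \qquad \|\rho\|^2 \leq n\Lambda/\beta^2, \qquad \|\xi\|^2 = 4T.
\end{equation}
For $F \in C_c^\infty(\R^n)$ we have $\int W\nabla F \, d\mu = -\int (Lg)F \, d\mu$, which is the first of the two formulas
\begin{equation}
\label{eq:IBP}
\int \nabla F \, d\mu = \int (\rho F + Y\nabla F) \, d\mu, \qquad \int \nabla F \, d\mu = \int \xi F \, d\mu.
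\end{equation}
The second is an ordinary integration by parts.

\bigskip

\noindent \underline{The Fisher information of a sum}: Let $N \geq 4$, let $X_1,\dots,X_N$ be independent with law $\mu$, and put $S = X_1 + \dots + X_N$. Abbreviate $Y(X_i)$, $\rho(X_i)$, $\xi(X_i)$ to $Y_i$, $\rho_i$, $\xi_i$. Fix distinct indices $i,j,k$. Apply the first formula of (\ref{eq:IBP}) in the variable $X_i$, with the other variables held fixed. Apply it again to the remainder in the variable $X_j$, and apply the second formula to the new remainder in the variable $X_k$. This gives
\begin{align*}
\EE\,\nabla F(S) &= \EE\big[\rho_i F(S)\big] + \EE\big[Y_i\nabla F(S)\big]\\
&= \EE\big[(\rho_i + Y_i\rho_j)F(S)\big] + \EE\big[Y_iY_j\nabla F(S)\big]\\
&= \EE\big[(\rho_i + Y_i\rho_j + Y_iY_j\xi_k)F(S)\big].
\end{align*}
By exchangeability each of the three terms is independent of the choice of distinct indices, so each may be averaged separately. Hence $\EE\,\nabla F(S) = \EE[U F(S)]$, where
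\[U = \frac{1}{N}\sum_i \rho_i + \binom{N}{2}^{-1}\sum_{i < j} Y_i\rho_j + \binom{N}{3}^{-1}\sum_{i < j < k} Y_iY_j\xi_k.\]
This means that the density $p$ of $S$ satisfies $\nabla p = -\EE[U \mid S = \cdot\,]\,p$ in the sense of distributions. Therefore $\sqrt{p} \in H^1(\R^n)$ and
\[4\int |\nabla\sqrt{p}|^2 \, dx \leq \EE|U|^2.\]
Any two summands in $U$ are orthogonal, because some variable $X_i$ occurs in only one of them, through a factor of mean zero. By independence and (\ref{eq:Norms}),
\[\EE|U|^2 \leq \frac{n\Lambda}{\beta^2}\Big( \frac{1}{N} + \frac{2\kappa}{N(N - 1)} \Big) + \frac{24\kappa^2\, T}{N(N - 1)(N - 2)}.\]

\bigskip

\noindent \underline{Comparison with the ground state}: Let $w^2$ be the density of $S/N$, with $w \geq 0$. Then $\int |\nabla w|^2 \, dx = N^2\int |\nabla\sqrt{p}|^2 \, dx$. Convexity of $V$ gives
\[\int Vw^2 \, dx = \EE\,V(S/N) \leq \EE\,V(X_1) = \lambda_1 - T.\]
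The Rayleigh principle now shows that $T \leq \int |\nabla w|^2 \, dx$. Since $N(N - 3) \leq (N - 1)(N - 2)$, it follows that
\[T \leq \frac{N^2}{4}\,\EE|U|^2 \leq \frac{n\Lambda}{4\beta^2}(N + 3\kappa) + \frac{6\kappa^2}{N - 3}\,T.\]
Take $N$ to be the least integer with $N \geq 12\kappa^2 + 3$. The last term is then at most $T/2$. Also $N + 3\kappa \leq 12\kappa^2 + 3\kappa + 4 \leq 13\kappa^2$, because $\kappa \geq 4$. We conclude that
\[T \leq \frac{13\kappa^2}{2\beta^2}\,n\Lambda = 104\,\beta^{-6}\,n\Lambda. \qedhere\]
\end{proof}

From now on $V = 0$, and we drop it from the notation.

\begin{lemma}
\label{lem:Position}
There is a positive definite matrix $a$ such that the ground state of $a^{-1/2}\Omega$ is isotropic.
\end{lemma}

\begin{proof}
For a positive definite matrix $a$ put $\Omega_a = a^{-1/2}\Omega$ and $C(a) = a^{1/2}\Cov(\Omega_a)\,a^{1/2}$. Changing variables shows that $C(a)$ is the covariance matrix of the ground state measure of $-\operatorname{div}(a\nabla)$ on the fixed domain $\Omega$. The lowest eigenvalue of this operator is simple, so $C(a)$ depends continuously on $a$.

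Let $0 < \varepsilon < 1/n$. The map
\[a \mapsto \varepsilon I + (1 - n\varepsilon)\frac{C(a)}{\tr C(a)}\]
sends the compact convex set of symmetric matrices with $a \geq \varepsilon I$ and $\tr a = 1$ into itself. By Brouwer's theorem it has a fixed point $a = a_\varepsilon$. For this matrix,
\begin{equation}
\label{eq:Fixed}
\Cov(\Omega_a) = t\,(I - \varepsilon a^{-1}) \quad \text{for some } t > 0.
\end{equation}
We claim that $a_\varepsilon^{-1}$ stays bounded as $\varepsilon \to 0$. Granting this, a subsequence of $a_\varepsilon$ converges to a positive definite matrix. The ratio of the largest to the smallest eigenvalue in (\ref{eq:Fixed}) tends to $1$, so by continuity the limit matrix has the required property.

To prove the claim, let $D$ be the diameter of $\Omega$ and fix a ball $B \subset \Omega$. By (\ref{eq:Fixed}), the largest variance for $\Omega_a$ occurs along a top eigenvector of $a$. The corresponding eigenvalue of $a$ is at least $1/n$, so $\Omega_a$ has width at most $\sqrt{n}D$ in that direction. Together with Theorem \ref{thm:Main} this gives
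\[\sigma(\Omega_a) \leq \sqrt{n}D \qquad \text{and} \qquad \Lambda(\Omega_a) \geq \frac{2}{5nD^2}.\]
Since $a \leq I$, the domain $\Omega_a$ contains a translate of $B$, and so $\lambda_1(\Omega_a) \leq \lambda_1(B)$.

For $z \in \Omega_a$ and $0 < r < 1$, let $w_z$ be the normalized positive ground state of the subdomain $(1 - r)\Omega_a + rz$, extended by zero. Its Rayleigh quotient is $(1 - r)^{-2}\lambda_1(\Omega_a)$. Expanding $w_z$ in the eigenfunctions of $\Omega_a$ shows that
\[\Lambda(\Omega_a)\big(1 - \langle w_z,u_1 \rangle^2\big) \leq \big((1 - r)^{-2} - 1\big)\lambda_1(\Omega_a),\]
where $\langle \cdot,\cdot \rangle$ is the inner product of $L^2(\R^n)$. We can therefore fix $r$, independently of $\varepsilon$, so that $\langle w_z,u_1 \rangle \geq 9/10$ for all $z \in \Omega_a$. It follows that $\langle w_z,w_{z'} \rangle \geq 1/2$ for all $z,z' \in \Omega_a$.

On the other hand, $w_z^2$ and $w_{z'}^2$ are translates of each other by $r(z - z')$, and have variance at most $\sigma(\Omega_a)^2$ in each direction. Split $\R^n$ along the perpendicular bisector of their barycenters. By Chebyshev's inequality, on each side one of the functions $w_z$, $w_{z'}$ has $L^2$ norm at most $2\sigma(\Omega_a)/(r|z - z'|)$. Hence
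\[\frac{1}{2} \leq \langle w_z,w_{z'} \rangle \leq \frac{4\sigma(\Omega_a)}{r|z - z'|}.\]
So the diameter of $\Omega_a$ is at most $8\sqrt{n}D/r$. Since $\Omega_a \supset a^{-1/2}B$, the claim follows.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:PPW}}
The upper bound is the inequality of \cite{PPW,Th}, and the last assertion is Lemma \ref{lem:Position}. Suppose the ground state is isotropic. The number $\beta$ in Lemma \ref{lem:Kinetic} is then $\Lambda\sigma^2$, which is at least $2/5$ by Theorem \ref{thm:Main}. Therefore
\[\lambda_1 = \int_\Omega |\nabla u_1|^2 \, dx \leq 104\,(5/2)^6\, n\Lambda \leq 26000\,n\,(\lambda_2 - \lambda_1). \qed\]

\end{document}
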